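\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ftwo}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pmone}{\{-1,1\}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\lone}[1]{\|\widehat{#1}\|_1}
\newcommand{\degtwo}{\deg_{\ftwo}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\AND}{\mathsf{AND}}

\title{Optimal Chang's-lemma-type bounds:\\ Fourier rank is linear in the spectral norm}
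\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a $\pmone$-valued Boolean function with Fourier rank $r(f)$, Fourier sparsity $k(f)$ and weight $\delta(f)=\Pr[f(x)=-1]$. Chakraborty, Mande, Mittal, Molli, Paraashar and Sanyal (FSTTCS, 2021) sharpened Chang's lemma for the Fourier support of $f$ by proving that $r(f)=O(\sqrt{k(f)\delta(f)}\log k(f))$. We improve both factors of this bound. In terms of the spectral norm $A=\lone{f}$, which is at most $3\sqrt{k(f)\delta(f)}$, we show that
\[
r(f)=O\left(A\log\frac{2k(f)}{A^2}\right).
\]
This gives $r(f)=O(\sqrt{k(f)\delta(f)}\log(2/\delta(f)))$, and determines up to constant factors the least weight of a Boolean function of given rank and sparsity.

Both bounds come from a structure theorem that does not involve sparsity: every Boolean function of spectral norm $A$ is $\epsilon$-close to a function of $O(A\log(1/\epsilon))$ parities. The earlier bounds were $O(A^2\log(1/\epsilon))$, by sampling, and $O(\epsilon^{-1}A\log 2A)$, by a theorem of Sanders. Our three bounds are optimal up to constant factors over the whole range of their parameters. We also obtain $r(f)=O(A\cdot\degtwo(f))$, so the parity decision tree bound of Tsang, Wong, Xie and Zhang (FOCS, 2013) can be achieved non-adaptively.
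\end{abstract}

\section{Introduction}

Chang's lemma~\cite{Chang02} says that a dense subset of an Abelian group can correlate strongly with only a few independent characters. Over $\ftwo^n$, whose characters are the parities $\chi_\alpha(x)=(-1)^{\alpha\cdot x}$, it takes the following form. See~\cite{IMR14} for a proof with this constant.

\begin{lemma}[Chang's lemma]\label{lem:chang}
Let $E\subseteq\ftwo^n$ have density $p>0$, and let $\eta>0$. The vectors $\alpha$ with $|\E_{x\in E}\chi_\alpha(x)|\ge\eta$ span a space of dimension at most $2\eta^{-2}\ln(1/p)$.
\end{lemma}

Let $f:\ftwo^n\to\pmone$ have \emph{weight} $\delta(f)=\Pr[f(x)=-1]$, and for a threshold $t>0$ let $\cS_t=\{\alpha:|\wh f(\alpha)|\ge1/t\}$. Taking $E=f^{-1}(-1)$ shows that the span of $\cS_t$ has dimension at most
\begin{equation}\label{eq:chang}
8\,(\delta(f)t)^2\ln(1/\delta(f)).
\end{equation}
Chakraborty et al.~\cite{CMM21} studied the case in which $\cS_t$ is the entire Fourier support $\supp(f)$. The size of the support is the \emph{Fourier sparsity} $k(f)$, the dimension of its span is the \emph{Fourier rank} $r(f)$, and the least $t$ with $\cS_t=\supp(f)$ is denoted $k'(f)$. Their main theorem is the following. It refines Sanyal's bound $r(f)=O(\sqrt{k(f)}\log k(f))$~\cite{San19} and the bound $r(f)=O(\delta(f)k(f)\log k(f))$ of Arunachalam et al.~\cite{ACL19}.

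\begin{theorem}[\cite{CMM21}]\label{thm:old}
If $f:\ftwo^n\to\pmone$ and $k(f)>1$, then $r(f)=O(\sqrt{k(f)\delta(f)}\log k(f))$.
\end{theorem}

They gave matching examples when $r(f)\le k(f)^{1/2-\Omega(1)}$. In this paper we replace the factor $\sqrt{k(f)\delta(f)}$ by a smaller quantity, the spectral norm, and we find the correct logarithmic factor for all values of the parameters. All implied constants below are absolute.

\subsection{Measures considered}

\paragraph{The spectral norm of $f$.} This is $\lone f=\sum_\alpha|\wh f(\alpha)|$. It satisfies $\lone f\le3\sqrt{k(f)\delta(f)}$ and can be much smaller. For instance, the product of $\AND_n$ with a new variable has spectral norm below $3$, weight $1/2$ and sparsity $2^n$. The structure of Boolean functions of small spectral norm was studied by Green and Sanders~\cite{GS08} and by Shpilka, Tal and Volk~\cite{STV17}. Tsang et al.~\cite{TWXZ13} showed that $f$ is constant on \emph{some} affine subspace of codimension $O(\lone f)$. That result is the main tool in~\cite{San19,CMM21}.

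\paragraph{The approximate Fourier rank of $f$.} For $\epsilon>0$, let $r_\epsilon(f)$ be the least dimension of a subspace $W$ with $\sum_{\alpha\notin W}\wh f(\alpha)^2\le\epsilon$. Up to the parametrization, this is the approximate Fourier dimension of Kannan et al.~\cite{KMSY18}. Given such a $W$, the function $f$ agrees with a function of $\dim W$ parities on all but an $\epsilon/2$ fraction of the inputs (see Section~\ref{sec:prelims}).

We know of two earlier bounds on $r_\epsilon(f)$ in terms of the spectral norm. Sampling characters, as in~\cite{BS92,Gro97}, gives $O(\lone f^2\log(1/\epsilon))$. Sanders~\cite{San07} proved an analogue of Chang's lemma by which $\cS_t$ spans $O(t\log(2\lone f))$ dimensions. With $t=\lone f/\epsilon$ this gives $O(\epsilon^{-1}\lone f\log(2\lone f))$.

\subsection{Our contributions}

\begin{enumerate}[leftmargin=*]
\item \textbf{Approximate rank and spectral norm.} Our main result is linear in the spectral norm and logarithmic in the error.

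\begin{theorem}\label{thm:approx}
For every $f:\ftwo^n\to\pmone$ and every $0<\epsilon\le1/2$,
\[
r_\epsilon(f)=O\big(\lone f\log(1/\epsilon)\big).
\]
\end{theorem}

Thus, at the codimension $O(\lone f)$ at which~\cite{TWXZ13} finds one constant affine subspace, $f$ is almost constant on almost all cosets of a single subspace.

\item \textbf{Rank, spectral norm and sparsity.} For the exact rank we prove the following.

\begin{theorem}\label{thm:rank}
Every $f:\ftwo^n\to\pmone$ with $k(f)>1$ satisfies
\[
r(f)=O\left(\lone f\cdot\min\left\{\log\frac{2k(f)}{\lone f^2},\ \degtwo(f)\right\}\right).
\]
\end{theorem}

Each of the two factors is at most a constant times the corresponding factor of Theorem~\ref{thm:old}.

\item \textbf{Rank, weight and sparsity.} In the original parameters, Theorem~\ref{thm:rank} yields the optimal form of Theorem~\ref{thm:old}.

\begin{theorem}\label{thm:weight}
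Every $f:\ftwo^n\to\pmone$ with $k(f)>1$ satisfies
\[
r(f)=O\left(\sqrt{k(f)\delta(f)}\,\log\frac2{\delta(f)}\right).
\]
Consequently
\[
\delta(f)=\Omega\left(\frac{r(f)^2}{k(f)\log^2\big(2+k(f)/r(f)^2\big)}\right)
\qquad\text{and}\qquad
r(f)=O\left(\delta(f)k'(f)\log\frac2{\delta(f)}\right).
\]
\end{theorem}

The last bound says that, at the threshold $t=k'(f)$, the square in Chang's bound~\eqref{eq:chang} can be removed while keeping the same logarithm. Ignoring the weight leaves the special case $r(f)=O(\sqrt{k(f)})$. So functions of rank $\omega(\sqrt{k(f)})$, whose existence is posed as a question in~\cite{CMM21}, do not exist.

\item \textbf{Tightness.} The composed Addressing functions of~\cite{CMM21} match these bounds.

\begin{theorem}\label{thm:tight}
For all real numbers $a,\kappa$ with $1\le a\le\sqrt\kappa$ there is a Boolean function $f$ with
\begin{gather*}
k(f)=\Theta(\kappa),\qquad \lone f=\Theta(a),\qquad \delta(f)=\Theta(a^2/\kappa),\qquad k'(f)=\Theta(\kappa/a),\\
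r(f)=\Theta\big(a\log(2\kappa/a^2)\big).
\end{gather*}
For all $a\ge1$ and $0<\epsilon\le1/8$ there is a Boolean function $f$ with $\lone f=\Theta(a)$ and $r_\epsilon(f)=\Omega(a\log(1/\epsilon))$.
\end{theorem}

As $a$ varies, the weight takes every order of magnitude from $1/\kappa$ to $1$, and the rank takes every order of magnitude from $\log\kappa$ to $\sqrt\kappa$.
\end{enumerate}

\subsection{Applications of our results}

The Fourier rank of $f$ is its non-adaptive parity decision tree complexity. It also equals the deterministic one-way communication complexity of $F(x,y)=f(x+y)$~\cite{MO09}. Tsang et al.~\cite{TWXZ13} constructed an adaptive parity decision tree of depth $O(\lone f\degtwo(f))$, and hence an interactive protocol for $F$ of that cost. By Theorem~\ref{thm:rank}, the same bound holds with the queries fixed in advance, and for $F$ with a single message.

Sampling characters gives $\ftwo$-linear sketches of $f$ of size $O(\lone f^2)$ with constant error~\cite{MO09,KMSY18}. For uniformly distributed inputs, Theorem~\ref{thm:approx} reduces the size to $O(\lone f)$.

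\section{Proof techniques}\label{sec:overview}

Theorems~\ref{thm:approx}--\ref{thm:weight} bound the spectral norm or the weight from below, so as in~\cite{CMM21} we call them lower bound results. Theorem~\ref{thm:tight} is the matching upper bound result and is a direct computation.

\subsection{Overview of the proof of Theorem~\ref{thm:approx}}

Following Sanyal~\cite{San19}, we enlarge a subspace $W$ step by step and group the characters outside $W$ into classes, the cosets of $W$. As $W$ grows, classes merge or are absorbed into $W$. We measure a class by its \emph{load}, which is essentially the $\ell_1$-norm of its Fourier coefficients. Put $A=\lone f$. The method of~\cite{TWXZ13} doubles the load of a typical class at a cost of $O(A)$ dimensions. A class may start with load $1/A$, so this method alone needs about $\log A$ doublings. Our task is to show that only $O(\log(1/\epsilon))$ doublings must be paid for at this price.

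Call $W$ \emph{stable} at rate $R$ if each further dimension merges or absorbs at most $R$ units of load, outside an exceptional set of small Fourier mass. The proof has three parts.

\begin{itemize}[leftmargin=*]
\item If $f$ is Boolean and $W$ is stable at rate $1/8$, then $W$ contains almost all of the Fourier mass. This follows from Lemma~\ref{lem:pointwise}(a), and it is the only point at which we need more than $|f|\le1$.

\item If $U\subseteq W$ are both stable at a large rate $R$, then a typical class that is not absorbed grows by a factor of only $R^{O(1)}$ between $U$ and $W$ (Lemma~\ref{lem:main}). The bound does not depend on $A$ or on $\dim W$.

\item Hence we can reach a stable subspace by making efficient extensions greedily. Whenever many classes have grown too much, we pass to a subspace that is stable at a much higher rate, and this absorbs most of them (Lemma~\ref{lem:step}). Stability at a higher rate is cheaper to achieve, and at rate $2A$ it is automatic, so this gives an induction.
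\end{itemize}

\paragraph{Outline of the proof of Lemma~\ref{lem:main}.} Let $f_J$ be the part of the Fourier expansion of $f$ that lies in a class $J$ of $W$. Stability of $W$ forces most of the $L^2$-norm of $f_J$ to come from points where $|f_J|$ is comparable to the load of $J$ (Lemma~\ref{lem:pointwise}(b)). By Chang's lemma, fixing a few parities then makes the conditional mean of $f_J$ that large. Stability of $U$ shows that the parities fixed for some classes hardly affect the others, so we can do this for many classes at once. If the classes have grown by a large factor, their contributions add up to more than $1$, which contradicts $|f|\le1$.

\subsection{Overview of the proofs of Theorems~\ref{thm:rank} and~\ref{thm:weight}}

We prove Theorem~\ref{thm:approx} relative to an initial subspace, with $A$ bounding only the $\ell_1$-norm outside that subspace. Taking $\epsilon=A^2/(4k(f))$ halves this bound, by the Cauchy--Schwarz inequality. The costs of successive halvings decay geometrically, which gives the sparsity bound in Theorem~\ref{thm:rank}. Theorem~\ref{thm:weight} follows on substituting $\lone f\le3\sqrt{k(f)\delta(f)}$.

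\section{Preliminaries}\label{sec:prelims}

We write $\log$ for the logarithm to base $2$ and $\E_C$ for the uniform average over a set $C$. For $g:\ftwo^n\to\R$ and $T\subseteq\ftwo^n$, put
\[
\wh g(\alpha)=\E[g\chi_\alpha],\qquad g_T=\sum_{\alpha\in T}\wh g(\alpha)\chi_\alpha .
\]
For a subspace $V$, a \emph{$V$-cell} is a coset of $V^\perp$, that is, a set obtained by fixing all the parities in $V$. If $L$ is a coset of $V$ and $h\in V^\perp$, then the characters in $L$ take a common value $\chi_L(h)$ at $h$, and
\begin{equation}\label{eq:shift}
g_L(x+h)=\chi_L(h)\,g_L(x).
\end{equation}
The functions $\chi_L$ are the distinct characters of $V^\perp$. This gives the following.

\begin{fact}\label{fact:cell}
Let $C$ be a $V$-cell and let $x\in C$. For each coset $L$ of $V$, the function $|g_L|$ is constant on $C$. Moreover $\E_C\,g=g_V(x)$ and $\E_C\,g^2=\sum_Lg_L(x)^2$, where the sum is over all cosets of $V$.
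\end{fact}

In particular, $|g|\le1$ implies $|g_V|\le1$. For Boolean $f$, Parseval's identity gives
\begin{equation}\label{eq:bias}
\E\big[1-|f_V|\big]\le\E\big[1-f_V^2\big]=\sum_{\alpha\notin V}\wh f(\alpha)^2 .
\end{equation}
The left side is twice the probability that $f(x)$ differs from the majority value of $f$ on the $V$-cell of $x$.

\begin{fact}[{see~\cite[Section 4]{CMM21}}]\label{fact:basic}
If $f:\ftwo^n\to\pmone$ and $k(f)>1$, then
\[
\lone f\le\sqrt{k(f)},\qquad \lone f\le3\sqrt{k(f)\delta(f)},\qquad k(f)\le8\,\delta(f)k'(f)^2 .
\]
\end{fact}

We use two more classical facts. By Bernstein's inequality, a real polynomial $P$ of degree at most $D$ satisfies $|P'(0)|\le2D\max_{|z|\le1/2}|P(z)|$. By the minimum distance of the Reed--Muller code, a nonzero function $\ftwo^n\to\ftwo$ of degree at most $D$ is nonzero on at least a $2^{-D}$ fraction of the inputs. We write $\degtwo(f)$ for the degree of the multilinear $\ftwo$-polynomial $P$ with $f=(-1)^P$.

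Finally, we need a consequence of Chang's lemma. Its proof is an $\ell_1$-increment argument of the kind used in~\cite{GS08,San07}.

\begin{lemma}\label{lem:flat}
Let $g:\ftwo^n\to\R$ satisfy $\lone g\le s$, where $s>0$. Let $V$ be a subspace and let $0<\eta,p<1$. There is a subspace $V'\supseteq V$ with $\dim(V'/V)\le16\eta^{-3}\ln(2/p)$ such that, in every $V'$-cell, less than a $p$ fraction of the points satisfy $|g-g_{V'}|\ge\eta s$.
\end{lemma}

\begin{proof}
Start with $V'=V$, and suppose that the conclusion fails on a cell $C$. Then there is a set $E\subseteq C$ of relative density at least $p/2$ on which $g-g_{V'}$ has constant sign and absolute value at least $\eta s$. Let $\Gamma=\{\alpha\notin V':|\E_E\chi_\alpha|\ge\eta/2\}$. Then
\[
\eta s\le|\E_E(g-g_{V'})|\le\sum_{\alpha\in\Gamma}|\wh g(\alpha)|+\eta s/2 .
\]
The cell $C$ is a translate of $(V')^\perp$, whose characters are indexed by $\ftwo^n/V'$. By Lemma~\ref{lem:chang}, $\Gamma$ spans at most $8\eta^{-2}\ln(2/p)$ dimensions modulo $V'$. Replace $V'$ by the span of $V'\cup\Gamma$. This increases $\sum_{\alpha\in V'}|\wh g(\alpha)|$ by at least $\eta s/2$, so it happens at most $2/\eta$ times.
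\end{proof}

\section{Lower bound proofs}

\subsection{Proof of Theorem~\ref{thm:approx}}

Theorem~\ref{thm:approx} is the case $W_*=\{0\}$ of the following statement.

\begin{theorem}\label{thm:relative}
Let $f:\ftwo^n\to\pmone$, let $W_*$ be a subspace, and let $A>0$ satisfy $\sum_{\alpha\notin W_*}|\wh f(\alpha)|\le A$. For every $0<\epsilon\le1/2$ there is a subspace $W\supseteq W_*$ with
\[
\dim(W/W_*)=O(A\log(1/\epsilon))\qquad\text{and}\qquad\sum_{\alpha\notin W}\wh f(\alpha)^2\le\epsilon .
\]
\end{theorem}

Fix $f$, $W_*$ and $A$. Until the final step of the proof we use only that $f$ takes values in $[-1,1]$. All subspaces of characters in this subsection contain $W_*$. Define the \emph{mass} and the \emph{load} of a set $T\subseteq\ftwo^n$ by
\[
m(T)=\sum_{\alpha\in T}\wh f(\alpha)^2,\qquad w(T)=\sum_{\alpha\in T}|\wh f(\alpha)|+A\cdot m(T).
\]
Both are additive over disjoint sets, and
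\begin{equation}\label{eq:load}
|f_T(x)|\le\|\wh{f_T}\|_1\le w(T),\qquad m(T)\le w(T)/A,\qquad w(\ftwo^n\setminus W_*)\le2A .
\end{equation}

A \emph{class} of a subspace $W$ is a coset $J\ne W$ of $W$ with $w(J)>0$. For a subspace $V\supseteq W$, the \emph{growth} of $J$ is
\[
\Delta_V(J)=\begin{cases}w(J)&\text{if }J\subseteq V,\\ \min\{w(J),\ w(J+V)-w(J)\}&\text{otherwise.}\end{cases}
\]
It is non-decreasing in $V$. If $\Delta_V(J)<w(J)$, then $J\not\subseteq V$ and $\Delta_V(J)=w(J+V)-w(J)$.

\begin{defi}[Stable subspace]
A subspace $W$ is \emph{$(R,\theta)$-stable} if some of its classes can be designated \emph{regular} in such a way that the other classes have total mass at most $\theta$, and
\begin{equation}\label{eq:stable}
\sum_{J\text{ regular}}\Delta_V(J)\le R\dim(V/W)\qquad\text{for every subspace }V\supseteq W.
\end{equation}
\end{defi}

Whenever a subspace is assumed stable, we fix such a designation. By~\eqref{eq:load}, every subspace is $(R,0)$-stable when $R\ge2A$.

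\subsubsection{Pointwise bounds at a stable subspace}

Let $J_1,\dots,J_q$ be classes of $W$, and let $X_i$ be the span of $W\cup J_1\cup\dots\cup J_i$. We call the sequence \emph{independent} if $J_i\not\subseteq X_{i-1}$ for all $i$. Its \emph{excesses} are the numbers $e_i=w(J_i+X_{i-1})-w(J_i)$. For an independent sequence, the sets $J_i+X_{i-1}$ partition $X_q\setminus W$, so
\[
w(X_q\setminus W)=\sum_i\big(w(J_i)+e_i\big).
\]
Part (a) of the next lemma is the mechanism behind the greedy folding of~\cite{TWXZ13}. Part (b) is a version of Sanders's analogue of Chang's lemma~\cite{San07}.

\begin{lemma}\label{lem:levelone}
Let $J_1,\dots,J_q$ be an independent sequence of classes of $W$. For every $x$,
\begin{enumerate}[label=(\alph*)]
\item $\sum_i\max\{|f_{J_i}(x)|-e_i,\,0\}\le1-|f_W(x)|$;
\item $\sum_i|f_{J_i}(x)|\le3\log\big(4+2w(X_q\setminus W)\big)$.
\end{enumerate}
\end{lemma}

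\begin{proof}
For $S\subseteq\{1,\dots,q\}$ let $J_S=W+\sum_{i\in S}J_i$, and consider the multilinear polynomial
\[
Q(y)=\sum_Sf_{J_S}(x)\prod_{i\in S}y_i .
\]
By independence, every $y\in\pmone^q$ equals $(\chi_{J_i}(h))_i$ for some $h\in W^\perp$. Then $Q(y)=f_{X_q}(x+h)$ by~\eqref{eq:shift}. So $|Q|\le1$ on $\pmone^q$, and hence on $[-1,1]^q$. Change the signs of the variables so that the linear coefficients are non-negative, and put $P(z)=Q(z,\dots,z)$. Then $|P|\le1$ on $[-1,1]$, $P(0)=f_W(x)$ and $P'(0)=\sum_i|f_{J_i}(x)|$. The coefficients of $P$ of degree at least two have absolute sum at most $\sum_ie_i\le w(X_q\setminus W)$.

(a) Evaluating $P$ at $1$ or $-1$, according to the sign of $f_W(x)$, gives
\[
|f_W(x)|+\sum_i\big(|f_{J_i}(x)|-e_i\big)\le1 .
\]
Apply this to the subsequence on which $|f_{J_i}(x)|>e_i$. That subsequence is independent, and passing to it does not increase any excess.

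(b) Let $D=\lceil\log(2+w(X_q\setminus W))\rceil$. For $|z|\le1/2$, the terms of $P$ of degree above $D$ contribute at most $2^{-D-1}w(X_q\setminus W)\le1/2$. The truncation of $P$ to degree $D$ is therefore bounded by $3/2$ on that interval. Bernstein's inequality gives $P'(0)\le3D$.
\end{proof}

\begin{lemma}\label{lem:pointwise}
There is an absolute constant $c_0$ with the following property. If $W$ is $(R,\theta)$-stable, then for every $x$ and every $M\ge1$,
\[
\textnormal{(a)}\ \ \sum_{J\text{ regular}}f_J(x)^2\le4R\big(1-|f_W(x)|\big),
\qquad
\textnormal{(b)}\ \sum_{\substack{J\text{ regular}\\ |f_J(x)|\le w(J)/M}}f_J(x)^2\le\frac{c_0R}{\sqrt M}.
\]
\end{lemma}

\begin{proof}
Write $a_J=|f_J(x)|$. Let $\cF$ be a family of regular classes with $a_J>0$, and fix numbers $0<s_J\le w(J)$ for $J\in\cF$. Start with $X=W$ and go through $\cF$ in non-increasing order of $a_J$. If $\Delta_X(J)<s_J$, select $J$ and replace $X$ by the span of $X\cup J$. The selected classes form an independent sequence, in which $J$ has excess less than $s_J$.

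Fix $z>0$ and consider $X$ just after all classes with $a_J\ge z$ have been examined. Each of these classes, selected or not, has $\Delta_X(J)\ge s_J$. By~\eqref{eq:stable},
\[
\sum_{J\in\cF:\ a_J\ge z}s_J\le R\cdot\#\{J\text{ selected}:a_J\ge z\}.
\]
Integrating over $z$ gives
\begin{equation}\label{eq:greedy}
\sum_{J\in\cF}a_Js_J\le R\sigma,\qquad\text{where }\ \sigma=\sum_{J\text{ selected}}a_J .
\end{equation}

(a) Take all regular classes with $a_J>0$, and $s_J=a_J/2$. Lemma~\ref{lem:levelone}(a) gives $\sigma/2\le1-|f_W(x)|$. Now apply~\eqref{eq:greedy}.

(b) Take the regular classes with $w(J)/(2M)<a_J\le w(J)/M$, and $s_J=w(J)$. The final subspace $X$ satisfies $w(X\setminus W)\le2\sum_{J\text{ selected}}w(J)\le4M\sigma$. Lemma~\ref{lem:levelone}(b) gives $\sigma\le3\log(4+8M\sigma)$, so $\sigma=O(\log2M)=O(\sqrt M)$. By~\eqref{eq:greedy}, $\sum_{J\in\cF}a_J^2\le R\sigma/M=O(R/\sqrt M)$. Sum this estimate over $M,2M,4M,\dots$.
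\end{proof}

\subsubsection{Growth between two stable subspaces}

The next lemma is the main step of the proof.

\begin{lemma}\label{lem:main}
There is an absolute constant $N_0$ such that, if $N\ge N_0$ and the subspaces $U\subseteq W$ are both $(N,1/N)$-stable, then
\[
m\big(\{\alpha\notin W:\ w(\alpha+W)\ge N^{40}\,w(\alpha+U)\}\big)\le62/N .
\]
\end{lemma}

\begin{proof}
We use the letter $I$ for classes of $U$, the letter $J$ for classes of $W$, and the letter $b$ for $U$-cells. Let $H\ge N$ be real and put $K=H^{40}$. Let $\cT$ be the family of regular classes $I$ of $U$ for which $J=I+W$ is a regular class of $W$ and
\begin{equation}\label{eq:ratio}
K\,w(I)\le w(J)<2K\,w(I).
\end{equation}
We show that $\cT$ has total mass less than $1/H$. This suffices. Indeed, the values $H=2^{j/40}N$ for $j=0,1,2,\dots$ cover all ratios of at least $N^{40}$, we have $\sum_j2^{-j/40}<60$, and the irregular classes of $U$ and $W$ have total mass at most $2/N$.

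Suppose then that $\cT$ has mass at least $1/H$. Both $U$ and $W$ satisfy~\eqref{eq:stable} with $R=H$, and we may take $H$ larger than any given constant. Set
\[
M=H^5,\qquad d=H^{16},\qquad\lambda=\frac K{4AH},\qquad\tau=\frac\lambda{4Md}.
\]
A \emph{configuration of length $q$} consists of
\begin{itemize}
\item an independent sequence $J_1,\dots,J_q$ of classes of $W$ with excesses $e_i\le w(J_i)/(8M)$;
\item functions $\phi_1,\dots,\phi_q$ from the set of $U$-cells to $[0,1]$ with $w(J_i)\,\E_b\phi_i(b)=\lambda$;
\item a subspace $V\supseteq U$, which need not contain $W$, and a $V$-cell $C_b\subseteq b$ for each $U$-cell $b$.
\end{itemize}
For these data, and any subspace $Y$, write
\[
\beta=\E_b\sum_{i=1}^q\phi_i(b)\,\big|\E_{C_b}f_{J_i}\big|,\qquad
\omega(Y)=\sum_{i=1}^qw(J_i\cap Y)\,\E_b\phi_i(b)\le q\lambda .
\]
We require a configuration to satisfy
\begin{equation}\label{eq:invariant}
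\beta\ge\frac{q\lambda}{4M}\qquad\text{and}\qquad\dim(V/U)\le qd+\frac{\omega(V)}\tau .
\end{equation}
Taking $V=U$ gives a configuration of length $0$. Step 1 bounds the length of every configuration. Steps 2--4 turn any configuration into a longer one, which is a contradiction.

\paragraph{Step 1: configurations are short.} By Lemma~\ref{lem:levelone}(a), for all $b$ and $x$ we have
\[
\sum_i\phi_i(b)|f_{J_i}(x)|\le1+\sum_i\phi_i(b)e_i .
\]
Averaging over $x\in C_b$ and then over $b$ gives $\beta\le1+q\lambda/(8M)$. Together with~\eqref{eq:invariant}, this yields $q\lambda\le8M$. Hence
\begin{equation}\label{eq:small}
q\le32AH^{-34}\qquad\text{and}\qquad\dim(V/U)\le5Mdq\le160AH^{-13}.
\end{equation}

\paragraph{Step 2: saturating $V$.} Suppose that some subspace $V'\supseteq V$ has $\omega(V')-\omega(V)>\tau\dim(V'/V)$. Replace $V$ by $V'$, and replace each $C_b$ by a $V'$-cell $C'\subseteq C_b$ that maximizes $\sum_i\phi_i(b)|\E_{C'}f_{J_i}|$. By convexity of the absolute value, $\beta$ does not decrease. So~\eqref{eq:invariant} still holds, and therefore so does~\eqref{eq:small}. After finitely many such replacements,
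\begin{equation}\label{eq:saturated}
\omega(V')-\omega(V)\le\tau\dim(V'/V)\qquad\text{for every subspace }V'\supseteq V.
\end{equation}

\paragraph{Step 3: choosing the next class.} Call $I\in\cT$ \emph{intact} if
\[
\Delta_V(I)<\frac{w(I)}{2M}\qquad\text{and}\qquad\Delta_{X_q}(I+W)<\frac{w(I+W)}{8M}.
\]
By the stability of $U$ and of $W$, the members of $\cT$ that are not intact have total load at most $2MH\dim(V/U)+8MHq$. This is $O(AH^{-7})$ by~\eqref{eq:small}. By~\eqref{eq:load}, their total mass is $O(H^{-7})$.

Write $|f_I(b)|$ for the constant value of $|f_I|$ on $b$. For a regular class $J$ of $W$, define
\[
u_J(b)=\sum_{\substack{I\subseteq J\text{ intact}\\ |f_I(b)|>w(I)/M}}|f_I(b)|^2,
\qquad
\ell_J(b)=\E_{C_b}\Big[f_J^2\cdot\mathbf 1\big\{|f_J|\le w(J)/M\big\}\Big].
\]
We have $\E_b|f_I(b)|^2=m(I)$. Applying Lemma~\ref{lem:pointwise}(b) to $U$ and to $W$ gives, respectively,
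\[
\E_b\sum_Ju_J(b)\ge H^{-1}-O(H^{-7})-c_0H^{-3/2}
\qquad\text{and}\qquad
\sum_J\ell_J(b)\le c_0H^{-3/2}\ \text{ for all }b.
\]
Call a pair $(J,b)$ \emph{good} if $u_J(b)>8\ell_J(b)$. The other pairs contribute at most $8c_0H^{-3/2}$ to $\E_b\sum_Ju_J(b)$. For large $H$, the good pairs therefore contribute at least $1/(2H)$.

Let $p_J$ be the fraction of cells $b$ for which $(J,b)$ is good. By~\eqref{eq:ratio},
\[
u_J(b)\le\sum_{I\in\cT,\ I\subseteq J}w(I)^2\le w(J)^2/K .
\]
It follows that
\[
\frac1{2H}\le\sum_Jp_J\frac{w(J)^2}K\le\frac{2A}K\max_J\,p_Jw(J).
\]
So there is a class $J$ with $p_Jw(J)\ge\lambda$. Put $J_{q+1}=J$. Let $\phi_{q+1}(b)=\lambda/(p_Jw(J))$ if $(J,b)$ is good, and $\phi_{q+1}(b)=0$ otherwise. Since $p_J>0$, the class $J$ contains an intact class. Hence $J_1,\dots,J_{q+1}$ is independent and $e_{q+1}<w(J)/(8M)$.

\paragraph{Step 4: making the new class contribute.} Let $(J,b)$ be good and let $x\in C_b$. Consider a class $I$ that occurs in the sum $u_J(b)$, and put $L=I+V$. Since $I$ is intact,
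\[
w(L\setminus I)<\frac{w(I)}{2M}<\frac{|f_I(b)|}2,
\]
and so $|f_{J\cap L}(x)|\ge|f_I(b)|/2$. Distinct such classes $I$ give distinct cosets $L$, because $I$ carries more than half of the load of $L$. Fact~\ref{fact:cell}, applied to $f_J$, now gives $\E_{C_b}f_J^2\ge u_J(b)/4$.

Subtract $\ell_J(b)<u_J(b)/8$ and use $|f_J|\le w(J)$. The sum $u_J(b)$ is non-empty, so it exceeds $w(J)^2/(2KM)^2$ by~\eqref{eq:ratio}. We obtain
\begin{equation}\label{eq:peak}
\Pr_{y\in C_b}\left[|f_J(y)|>\frac{w(J)}M\right]\ge\frac{u_J(b)}{8w(J)^2}>\frac1{32K^2M^2}.
\end{equation}

Apply Lemma~\ref{lem:flat} to $g=f_J$ and $V$, with $s=w(J)$, $\eta=1/(2M)$ and $p=1/(32K^2M^2)$. This gives a single subspace $V'\supseteq V$, independent of $b$, with
\[
\dim(V'/V)\le128M^3\ln(64K^2M^2)\le d
\]
for large $H$. Each $C_b$ is a union of $V'$-cells. If $(J,b)$ is good, then by~\eqref{eq:peak} some $y\in C_b$ has both $|f_J(y)|>w(J)/M$ and $|f_J(y)-(f_J)_{V'}(y)|<w(J)/(2M)$. Let $C_b'$ be the $V'$-cell of $y$. Then
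\[
\big|\E_{C_b'}f_J\big|\ge\frac{w(J)}{2M}.
\]
For all other $b$, let $C_b'$ be any $V'$-cell in $C_b$.

We check~\eqref{eq:invariant} for $V'$ and the cells $C_b'$. For $i\le q$, Fact~\ref{fact:cell} gives
\[
\big|\E_{C_b'}f_{J_i}-\E_{C_b}f_{J_i}\big|\le w(J_i\cap V')-w(J_i\cap V).
\]
By~\eqref{eq:saturated}, the first $q$ terms of $\beta$ thus lose at most $\tau d=\lambda/(4M)$ in total. The new term is at least $\E_b\phi_{q+1}(b)\cdot w(J)/(2M)=\lambda/(2M)$. So $\beta$ increases by at least $\lambda/(4M)$. The dimension increases by at most $d$, and the value of $\omega$ does not decrease. We have built a configuration of length $q+1$, as required.
\end{proof}

\subsubsection{Finding a stable subspace}

By an \emph{extension of $W$ of cost $D$} we mean a subspace $W'\supseteq W$ with $\dim(W'/W)\le D$. Put $\theta_0=\min\{1/136,\,N_0^{-1/4}\}$.

\begin{lemma}\label{lem:step}
There is an absolute constant $c_1$ with the following property. Let $0<\theta\le\theta_0$ and $R>0$. Suppose that every subspace has a $(\theta^{-4},\theta^4)$-stable extension of cost $D$. Then every subspace has an $(R,\theta)$-stable extension of cost
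\[
17\theta^{-2}D+\frac{c_1A\log(1/\theta)}R .
\]
\end{lemma}

\begin{proof}
Put $N=\theta^{-4}$, $K=N^{40}$ and $\gamma=1/160$, so that $K^\gamma=1/\theta$. Let $U$ be an $(N,1/N)$-stable extension of cost $D$ of the given subspace. For $W\supseteq U$ and $\alpha\in\supp(f)\setminus W$, define
\[
\rho_W(\alpha)=\frac{w(\alpha+W)}{w(\alpha+U)},\qquad
h_W(\alpha)=\min\{\rho_W(\alpha),2K\}^\gamma\in[1,2/\theta].
\]
Both are non-decreasing in $W$ for as long as $\alpha\notin W$. Let $Z_W$ be the set of such $\alpha$ with $\rho_W(\alpha)\ge K$. Call a class $J$ of $W$ \emph{active} if
\begin{equation}\label{eq:active}
m(J)\ge\frac{\theta\,w(J)}{4A}\qquad\text{and}\qquad m(J\cap Z_W)\le\frac{\theta\,m(J)}4 .
\end{equation}
By~\eqref{eq:load}, the inactive classes have total mass at most
\begin{equation}\label{eq:inactive}
\theta/2+4m(Z_W)/\theta .
\end{equation}

\paragraph{A potential function.} For $T$ disjoint from $W$, let
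\[
g_W(T)=\frac{4A}\theta\sum_{\alpha\in T\cap\supp(f)}\wh f(\alpha)^2h_W(\alpha)\le8\theta^{-2}w(T).
\]
Put $\psi(s,y)=s\ln(1+y/s)$ and $\Lambda=1+\ln(1+8\theta^{-2})$, and define
\[
\Phi(W)=\Lambda\,w(W\setminus U)+\sum_{J\text{ a class of }W}\psi\big(w(J),g_W(J)\big).
\]
The term of $J$ is at most $(\Lambda-1)w(J)$, so $0\le\Phi(W)\le2A\Lambda$. We claim that, for $V\supseteq W$,
\begin{equation}\label{eq:gain}
\Phi(V)-\Phi(W)\ge\frac\gamma{16}\sum_{J\text{ an active class of }W}\Delta_V(J).
\end{equation}
In particular, $\Phi$ is non-decreasing.

The function $\psi$ is concave and homogeneous of degree one, and hence superadditive. Splitting each class of $V$ into classes $J$ of $W$, we get
\[
\Phi(V)\ge\Lambda\,w(V\setminus U)+\sum_{J\not\subseteq V}\psi\big(w(J),g_V(J)\big).
\]
Compare the right side with $\Phi(W)$ one class at a time. A class $J\subseteq V$ gains at least $w(J)=\Delta_V(J)$. Any other class gains a non-negative amount, since $g_V(J)\ge g_W(J)$.

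Now let $J\not\subseteq V$ be active, and put $\xi=\Delta_V(J)/w(J)\in[0,1]$. For $\alpha\in(J\cap\supp(f))\setminus Z_W$ we have $\rho_V(\alpha)\ge(1+\xi)\rho_W(\alpha)$ and $(1+\xi)\rho_W(\alpha)\le2K$. Hence
\[
h_V(\alpha)\ge(1+\xi)^\gamma h_W(\alpha)\ge(1+\gamma\xi/2)\,h_W(\alpha).
\]
These $\alpha$ account for at least half of $g_W(J)$. Indeed, the sum of $\wh f(\alpha)^2h_W(\alpha)$ over $J$ is at least $m(J)$, while by~\eqref{eq:active} its part over $J\cap Z_W$ is at most $m(J)/2$. So $g_V(J)\ge(1+\gamma\xi/4)g_W(J)$. Also $g_W(J)\ge w(J)$, again by~\eqref{eq:active}. The gain of $J$ is therefore
\[
w(J)\ln\frac{w(J)+g_V(J)}{w(J)+g_W(J)}\ge w(J)\ln(1+\gamma\xi/8)\ge\frac\gamma{16}\Delta_V(J).
\]
This proves~\eqref{eq:gain}.

\paragraph{The algorithm.} Start with $W=U$, and repeat the following until neither case applies.
\begin{enumerate}[label=(\roman*)]
\item If $m(Z_W)>\theta^2/8$, replace $W$ by an $(N,1/N)$-stable extension $W'$ of cost $D$.
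\item Otherwise, if some $V\supseteq W$ has $\sum_{J\text{ active}}\Delta_V(J)>R\dim(V/W)$, replace $W$ by $V$.
\end{enumerate}
In case (i) we have $Z_W\setminus W'\subseteq Z_{W'}$, and Lemma~\ref{lem:main} gives $m(Z_{W'})\le62\theta^4\le\theta^2/16$. So $m(W'\setminus W)\ge\theta^2/16$. The total mass is at most $1$, so case (i) occurs at most $16\theta^{-2}$ times. Together with the choice of $U$, these steps cost at most $17\theta^{-2}D$.

In case (ii), $\Phi$ increases by at least $(\gamma R/16)\dim(V/W)$. These steps cost at most $32A\Lambda/(\gamma R)=O(A\log(1/\theta)/R)$ in total.

Every step enlarges $W$, so the algorithm stops. At that point~\eqref{eq:inactive} is at most $\theta$, and~\eqref{eq:stable} holds with the active classes as the regular ones.
\end{proof}

\begin{corollary}\label{cor:stable}
If $0<\theta\le\theta_0$ and $0<R\le1/\theta$, then every subspace has an $(R,\theta)$-stable extension of cost $2c_1A\log(1/\theta)/R$.
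\end{corollary}

\begin{proof}
Suppose that the statement holds for the pair $(\theta^{-4},\theta^4)$. Then Lemma~\ref{lem:step} applies with $D=8c_1A\theta^4\log(1/\theta)$. Since $\theta\le1/136$ and $\theta\le1/R$,
\[
17\theta^{-2}D=136\,c_1A\theta^2\log(1/\theta)\le c_1A\log(1/\theta)/R .
\]
So the statement holds for $(R,\theta)$. Finitely many repetitions of this reduction lead to a pair whose first entry is at least $2A$. For such a pair every subspace is already stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
Put $\theta=\min\{\theta_0,\epsilon/2\}$. By Corollary~\ref{cor:stable}, $W_*$ has a $(1/8,\theta)$-stable extension $W$ of cost $O(A\log(1/\epsilon))$. Let $v$ be the mass outside $W$. Average Lemma~\ref{lem:pointwise}(a) over $x$ and apply~\eqref{eq:bias}, which uses that $f$ is Boolean. This gives
\[
v-\theta\le\sum_{J\text{ regular}}m(J)\le\tfrac12\,\E\big[1-|f_W|\big]\le v/2 .
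\]
Hence $v\le2\theta\le\epsilon$.
\end{proof}

\begin{remark}
For an arbitrary $f:\ftwo^n\to[-1,1]$, taking $R=\epsilon/8$ in the last proof gives $v\le\theta+4R\le\epsilon$. So $r_\epsilon(f)=O(\lone f\,\epsilon^{-1}\log(1/\epsilon))$ for all such functions, which is again linear in the spectral norm.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:rank} (and Theorem~\ref{thm:weight})}

In this subsection we write $k$, $r$ and $\delta$ for $k(f)$, $r(f)$ and $\delta(f)$.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $A_i=2^{-i}\lone f$. We construct subspaces $\{0\}=W_0\subseteq W_1\subseteq\cdots$ with $\sum_{\alpha\notin W_i}|\wh f(\alpha)|\le A_i$. Given $W_i$, apply Theorem~\ref{thm:relative} with $W_*=W_i$, $A=A_i$ and $\epsilon=A_i^2/(4k)\le1/4$, and call the result $W_{i+1}$. By the Cauchy--Schwarz inequality,
\[
\sum_{\alpha\notin W_{i+1}}|\wh f(\alpha)|\le\sqrt{k\epsilon}=A_{i+1}.
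\]
Once $A_i<1/k'(f)$, the subspace $W_i$ contains $\supp(f)$. Therefore
\[
r=O\left(\sum_{i\ge0}2^{-i}\lone f\Big(2i+\log\frac{4k}{\lone f^2}\Big)\right)
=O\left(\lone f\log\frac{2k}{\lone f^2}\right).
\]

For the second bound let $D=\degtwo(f)\ge1$, and let $W$ be given by Theorem~\ref{thm:approx} with $\epsilon=2^{-D}$. Suppose that $W$ misses some $\alpha_0\in\supp(f)$, and choose $h\in W^\perp$ with $\alpha_0\cdot h=1$. The indicator of the event $f(x+h)\ne f(x)$ is then a nonzero $\ftwo$-polynomial of degree at most $D-1$. Thus
\[
2^{1-D}\le\Pr_x[f(x+h)\ne f(x)]=\sum_{\alpha:\ \alpha\cdot h=1}\wh f(\alpha)^2\le\sum_{\alpha\notin W}\wh f(\alpha)^2\le2^{-D},
\]
a contradiction. So $r\le\dim W=O(\lone f\,D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
The function $z\mapsto z\log(72k/z^2)$ is increasing on $(0,3\sqrt k\,]$, because $72>9e^2$. Theorem~\ref{thm:rank} and the inequality $\lone f\le3\sqrt{k\delta}$ therefore give $r=O(\sqrt{k\delta}\log(8/\delta))$. This is the first bound.

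Put $y=r^2/k$. We have shown that $y=O(\delta\log^2(2/\delta))$. In particular $y=O(\sqrt\delta)$, so $\log(2/\delta)=O(\log(2+1/y))$. Substituting this back gives $\delta=\Omega(y/\log^2(2+1/y))$, which is the second bound. The third follows from the first, since $\sqrt{k\delta}\le\sqrt8\,\delta k'(f)$ by Fact~\ref{fact:basic}.
\end{proof}

\section{Upper bound proofs}

\subsection{The functions and their properties}

We use the following function from~\cite{CMM21}. Let $t\ge2$ and $t'\ge8$ be powers of two. The input of $\AD_{t,t'}$ consists of an address $x\in\ftwo^{\log t}$ and a block $y_b\in\ftwo^{\log t'}$ for each $b\in\ftwo^{\log t}$. The output is $-1$ exactly when all bits of $y_x$ equal $1$. The first four values in the next claim were computed in~\cite{CMM21}.

\begin{claim}\label{claim:AD}
The function $f=\AD_{t,t'}$ satisfies
\[
r(f)=t\log t'+\log t,\qquad k(f)=1+t^2(t'-1),\qquad k'(f)=tt'/2,\qquad\delta(f)=1/t' .
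\]
Moreover, $t\le\lone f\le3t$ and $r_{1/t'}(f)\ge\frac t3(\log t'-2)$.
\end{claim}

\begin{proof}
Expanding the indicator of each address and of each all-ones block gives
\[
f(x,y)=1-\frac2{t'}-\frac2{tt'}\sum_b\ \sum_{\alpha\in\ftwo^{\log t}}\ \sum_{0\ne\beta\in\ftwo^{\log t'}}(-1)^{|\beta|}\chi_\alpha(b)\,\chi_\alpha(x)\chi_\beta(y_b),
\]
where $|\beta|$ is the Hamming weight. So each block contributes $t(t'-1)$ distinct characters, each with a coefficient of magnitude $2/(tt')$, and together these characters span the whole space. All assertions except the last follow.

The non-constant characters have total mass $4(t'-1)/t'^2\ge2/t'$. A subspace $W$ that misses mass at most $1/t'$ therefore contains at least half of them. Hence there are at least $t/3$ blocks for which $W$ contains at least a quarter of the characters of the block. Project $W$ onto the $y$-coordinates. For each of these blocks, the image contains at least $(t'-1)/4$ nonzero vectors supported on that block, and they span at least $\log t'-2$ dimensions. The blocks are disjoint, so these dimensions add.
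\end{proof}

\subsection{Setting the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Let $t$ be the power of two in $[2a,4a)$. For the first part, let $t'$ be the power of two in $[8\kappa/a^2,16\kappa/a^2)$ and apply Claim~\ref{claim:AD}. For the second part, let $t'$ be the largest power of two that is at most $1/\epsilon$. Then $t'\ge8$, and $f=\AD_{t,t'}$ has $r_\epsilon(f)\ge r_{1/t'}(f)=\Omega(a\log(1/\epsilon))$.
\end{proof}

\section{Conclusions}

We have determined, up to constant factors, the largest Fourier rank of a Boolean function with given sparsity and spectral norm, or with given sparsity and weight. We have also determined the largest approximate Fourier rank for given spectral norm and error. The functions $\AD_{t,t'}$ are extremal, up to constant factors, for all three problems.

\paragraph{Open problems.} Our constants are large, and the method does not identify the best ones. A complete decision tree with a new variable at each node, which outputs the last variable it reads, has $r(f)=2\sqrt{k(f)}-1$. See~\cite{Tar06} for the corresponding question for plateaued functions. We do not know whether any Boolean function has larger rank.

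Does $\cS_t$ span $O(\lone f\log(2+t/\lone f))$ dimensions for every Boolean $f$ and every threshold $t$? If so, the subspace in Theorem~\ref{thm:approx} could be taken to be the span of the characters whose coefficients have magnitude at least $\epsilon/\lone f$. Finally, the logarithmic gap left in~\cite{CMM21} for the max-rank-entropy threshold is not closed by our results.

\begin{thebibliography}{99}

\bibitem{ACL19} S.~Arunachalam, S.~Chakraborty, T.~Lee, M.~Paraashar and R.~de Wolf. Two new results about quantum exact learning. In \emph{ICALP}, 2019.

\bibitem{BS92} J.~Bruck and R.~Smolensky. Polynomial threshold functions, $AC^0$ functions, and spectral norms. \emph{SIAM J. Comput.}, 21(1), 1992.

\bibitem{CMM21} S.~Chakraborty, N.~S. Mande, R.~Mittal, T.~Molli, M.~Paraashar and S.~Sanyal. Tight Chang's-lemma-type bounds for Boolean functions. In \emph{FSTTCS}, 2021. Section numbers refer to arXiv:2012.02335.

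\bibitem{Chang02} M.-C. Chang. A polynomial bound in Freiman's theorem. \emph{Duke Math. J.}, 113(3), 2002.

\bibitem{GS08} B.~Green and T.~Sanders. Boolean functions with small spectral norm. \emph{Geom. Funct. Anal.}, 18(1), 2008.

\bibitem{Gro97} V.~Grolmusz. On the power of circuits with gates of low $L_1$ norms. \emph{Theoret. Comput. Sci.}, 188, 1997.

\bibitem{IMR14} R.~Impagliazzo, C.~Moore and A.~Russell. An entropic proof of Chang's inequality. \emph{SIAM J. Discrete Math.}, 28(1), 2014.

\bibitem{KMSY18} S.~Kannan, E.~Mossel, S.~Sanyal and G.~Yaroslavtsev. Linear sketching over $\ftwo$. In \emph{CCC}, 2018.

\bibitem{MO09} A.~Montanaro and T.~Osborne. On the communication complexity of XOR functions. arXiv:0909.3392, 2009.

\bibitem{San07} T.~Sanders. The Littlewood--Gowers problem. \emph{J. Anal. Math.}, 101, 2007. arXiv:math/0605522.

\bibitem{San19} S.~Sanyal. Fourier sparsity and dimension. \emph{Theory of Computing}, 15(11), 2019.

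\bibitem{STV17} A.~Shpilka, A.~Tal and B.~L. Volk. On the structure of Boolean functions with small spectral norm. \emph{Comput. Complexity}, 26(1), 2017.

\bibitem{Tar06} Yu.~Tarannikov. On affine rank of spectrum support for plateaued function. Cryptology ePrint Archive, Paper 2005/399.

\bibitem{TWXZ13} H.~Y. Tsang, C.~H. Wong, N.~Xie and S.~Zhang. Fourier sparsity, spectral norm, and the log-rank conjecture. In \emph{FOCS}, 2013.

\end{thebibliography}

\end{document}
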